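# Noncommutative crepant resolutions need not be derived equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iyama and Reiten proved that all noncommutative crepant resolutions of a normal Gorenstein domain of dimension at most three are derived equivalent. Van den Bergh conjectured that this holds in every dimension. We disprove the conjecture with an explicit isolated Gorenstein singularity of dimension eight. It has two noncommutative crepant resolutions, one with even Euler form and one with odd Euler form. Counterexamples in every dimension at least eight follow.

## 1. Introduction

Let $R$ be a normal Gorenstein domain. A *noncommutative crepant resolution* (NCCR) of $R$ is an algebra $\Lambda=\operatorname{End}_R(M)$, with $M\ne0$ finitely generated and reflexive, which is a maximal Cohen–Macaulay (MCM) $R$-module and satisfies $\operatorname{gl.dim}\Lambda_{\mathfrak p}=\operatorname{ht}\mathfrak p$ for all primes $\mathfrak p$. It is enough to require these global dimensions to be finite [V1, Lemma 4.2].

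Van den Bergh [V1, Conjecture 4.6] conjectured that all crepant resolutions of $R$, commutative or not, are derived equivalent. The following special case is called the *noncommutative Bondal–Orlov conjecture* in [IW].

**Conjecture.** All NCCRs of a normal Gorenstein domain are derived equivalent.

### Previous results

Iyama and Reiten proved the conjecture for $\dim R\le3$ [IR, Corollary 8.8]. Iyama and Wemyss extended this to Cohen–Macaulay rings of dimension at most three, and gave a sufficient depth condition in higher dimensions [IW].

In higher dimensions the conjecture is also known for special families of NCCRs. These include those given by windows for quasi-symmetric representations [HS], and toric NCCRs for weakly symmetric unimodular torus representations [SV]. See [V2] for a survey. To my knowledge, the conjecture was open in every dimension at least four.

### New results

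We show that the dimension hypothesis in the Iyama–Reiten theorem cannot be removed.

Let $k$ be an algebraically closed field of characteristic different from $2$, and fix distinct $\lambda_0,\dots,\lambda_3\in k$. Grade $k[x_0,\dots,x_3,y_0,\dots,y_3,t_0,t_1,t_2]$ by
$$\deg x_i=(1,0),\quad \deg y_i=(0,1),\quad \deg t_0=(-2,-1),\quad \deg t_1=\deg t_2=(-1,-2).$$
From now on, $R$ denotes the part of degree $(0,0)$ of
$$k[x,y,t]\Big/\Big(t_0\sum x_i^2+t_1\sum x_iy_i+t_2\sum\lambda_ix_iy_i\Big).$$

**Theorem A.** *The ring $R$ is a normal Gorenstein domain of dimension $8$ with exactly one singular point $\mathfrak m$. There are MCM modules $M_0,M_1$, each having $R$ as a direct summand, such that $\Lambda_0=\operatorname{End}_R(M_0)$ and $\Lambda_1=\operatorname{End}_R(M_1)$ are NCCRs and*
$$D^b(\operatorname{mod}\Lambda_0)\not\simeq D^b(\operatorname{mod}\Lambda_1)$$
*as triangulated categories. The same holds after completion at $\mathfrak m$.*

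The theorem excludes all triangle equivalences, whether or not they are linear over $R$ or $k$.

**Theorem B.** *For every $d\ge8$ there is a complete local normal Gorenstein domain of dimension $d$ with at least $\lfloor d/8\rfloor+1$ NCCRs, no two of which are derived equivalent.*

In characteristic zero, an NCCR $\operatorname{End}_R(M)$ with $R$ a summand of $M$ is a strongly crepant categorical resolution [V2, §2.2]. So Theorem A also disproves the uniqueness of strongly crepant categorical resolutions predicted by Kuznetsov [K, Conjecture 4.10].

Dimensions $4$ to $7$ are not decided here. Neither is the original Bondal–Orlov conjecture on commutative resolutions.

### Method

The ring $R$ is the cone over a Fano sevenfold $F$ whose derived category contains that of a threefold $X$. A spherical twist on $X$ turns one Lefschetz decomposition into another (§3). Both extend to $F$ (§4), and both give NCCRs of $R$ (§§5–6). The twist changes the parity of the Euler form (§7).

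The passage from $X$ to $F$ is Orlov's Cayley trick [O1]. The passage from a Lefschetz decomposition to a categorical resolution of the cone is due to Kuznetsov [K]. We find tilting objects by the silting reduction method of Iyama and Yang [IY]. The use of a twist was suggested by the examples of Chang–Haiden–Schroll [CHS] and Nordskova [N] of exceptional collections not related by mutations.

### Conventions

Modules are right modules. For a variety $Z$, we write $D(Z)=D^b(\operatorname{coh}Z)$, with Grothendieck group $K(Z)$ and Euler form $\chi$. All functors are derived. Tensor products are often written by juxtaposition, and pullbacks of vector bundles are sometimes suppressed.

We put $\mathbb P(V)=\operatorname{Proj}\operatorname{Sym}V$. A semiorthogonal decomposition has no morphisms from right to left. The smallest triangulated subcategory containing $T$ and closed under summands is $\operatorname{thick}(T)$.

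## 2. The parity invariant

Let $\Lambda$ be a module-finite algebra of finite global dimension over a noetherian local ring $A$. Let $D_{\rm fl}(\Lambda)\subset D^b(\operatorname{mod}\Lambda)$ consist of the complexes with finite length cohomology. On its Grothendieck group define
$$\chi_\Lambda(U,U')=\sum_n(-1)^n\operatorname{length}_A\operatorname{Hom}(U,U'[n]).$$
Call $\Lambda$ *even* if $\chi_\Lambda(U,U)$ is always even, and *odd* otherwise.

**Lemma 2.1.** *Let $\Lambda,\Gamma$ be derived equivalent NCCRs of a normal Gorenstein domain $A$. There is a ring automorphism $\sigma$ of $A$ such that $\Lambda_{\mathfrak p}$ and $\Gamma_{\sigma(\mathfrak p)}$ have the same parity for every prime $\mathfrak p$.*

*Proof.* Both algebras have centre $A$. By Rickard's theory [R], there is a tilting complex $T$ over $\Lambda$ with a ring isomorphism $\Gamma':=\operatorname{End}(T)\cong\Gamma$, and the natural map from $A$ to the centre of $\Gamma'$ is bijective. The isomorphism therefore induces an automorphism $\sigma$ of $A$, and identifies $\Gamma'_{\mathfrak p}$ with $\Gamma_{\sigma(\mathfrak p)}$.

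The localization $T_{\mathfrak p}$ is a tilting complex [IR, Lemma 2.7]. It gives an $A_{\mathfrak p}$-linear derived equivalence between $\Lambda_{\mathfrak p}$ and $\Gamma'_{\mathfrak p}$. Such an equivalence preserves the lengths of Hom modules. It preserves $D_{\rm fl}$, which consists of the objects whose endomorphism ring has finite length. Hence it preserves parity. ∎

**Lemma 2.2.** *Let $(A,\mathfrak n)$ be a noetherian local $k$-algebra with residue field $k$, and let $\Lambda$ be a module-finite $A$-algebra of finite global dimension. Let $A\to A'$ be a flat map of noetherian local rings such that $\mathfrak nA'$ is the maximal ideal. Then $\Lambda\otimes_AA'$ has finite global dimension and the same parity as $\Lambda$.*

*Proof.* The algebra $\Lambda/\operatorname{rad}\Lambda$ is a product of matrix algebras over $k$. So $-\otimes_AA'$ induces a bijection on simple modules. It also preserves projective resolutions and lengths, and commutes with Ext. Finally, global dimension is detected on simple modules [IR, Proposition 2.2]. ∎

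## 3. Two decompositions of a threefold

Let $P=\mathbb P^3_x\times\mathbb P^3_y$ and $N=\mathcal O(0,1)$. Let $i:X\hookrightarrow P$ be the zero scheme of
$$s=\Big(\sum x_i^2,\ \sum x_iy_i,\ \sum\lambda_ix_iy_i\Big).$$
Let $S=\{\sum x_i^2=0\}\subset\mathbb P^3_x$, a smooth quadric surface. The vectors $(x_i)$ and $(\lambda_ix_i)$ are dependent only at the four coordinate points, none of which lies on $S$. They therefore define an exact sequence of vector bundles
$$0\to\mathcal O_S(-1)^2\to\mathcal O_S^4\to E\to0 .$$
Thus $r:X=\mathbb P(E)\to S$ is a $\mathbb P^1$-bundle with tautological bundle $N$. In particular, $X$ is a smooth threefold. We have
$$\omega_X=N^{-2},\qquad \det E=\mathcal O_S(2),\qquad \chi(E^\vee)=4-8=-4.$$

Call a triangulated subcategory $\mathcal A\subset D(X)$ a *Lefschetz centre* if $D(X)=\langle\mathcal A,\mathcal AN\rangle$ is a semiorthogonal decomposition. Every $g\in K(X)$ then has a unique expression
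$$g=hN+h'N^2,\qquad h,h'\in K(\mathcal A).$$
Define
$$q_{\mathcal A}(g)=\chi(g,h)=-\chi(h,h'). \tag{1}$$
The second equality follows from $\chi(hN,h)=0$ and Serre duality.

Call $\mathcal A$ *positive* if $\mathcal A=\operatorname{thick}(G)$ for an object $G$ satisfying
$$\operatorname{Hom}(G,GN^b[2b+n])=0\qquad\text{for all }b\ge0,\ n>0. \tag{2}$$

**Proposition 3.1.** *There are positive Lefschetz centres $\mathcal A_0=r^*D(S)$ and $\mathcal A_1$ with the following properties.*

(a) *$q_{\mathcal A_0}(r^*\alpha\cdot N^b)\in\{0,-4\}$ for every line bundle $\alpha$ on $S$ and $0\le b\le3$.*

(b) *$q_{\mathcal A_1}(N)=-1$.*

*Proof.* The projective bundle formula shows that $\mathcal A_0$ is a Lefschetz centre. Let $G_S$ be a tilting bundle on $S\cong\mathbb P^1\times\mathbb P^1$, and put $G_0=r^*G_S$. For $b\ge0$,
$$\operatorname{Hom}(G_0,G_0N^b[m])=H^m(S,G_S^\vee\otimes G_S\otimes\operatorname{Sym}^bE).$$
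This vanishes if $m>2$, and also if $b=0$ and $m>0$. So (2) holds.

For (a), the relation $N^2-EN+\det E=0$ in $K(X)$ gives
$$1=E^\vee N-(\det E)^{-1}N^2,\qquad N^3=-(\det E)N+EN^2.$$
By (1), the value in (a) is $\chi(E^\vee)=-4$ for $b=0,3$. It is zero for $b=1,2$, since then $h'=0$ or $h=0$.

*Construction of $\mathcal A_1$.* Let $C=S\cap\{x_0=0\}$. This is a smooth conic with $C^2=2$ on $S$. Write $\mathcal O_C(a)=\mathcal O_S(a)|_C$, and put
$$\ell=C\times\{(1:0:0:0)\}\subset X.$$
The normal bundle of $\ell$ in $S\times\mathbb P^3$ is $\mathcal O_C(1)\oplus\mathcal O_C^3$. Its normal bundle in $X$ is the kernel of the map to $\mathcal O_C(1)^2$ given by
$$(u,v_1,v_2,v_3)\mapsto\Big(u+\sum_{i=1}^3x_iv_i,\ \ \lambda_0u+\sum_{i=1}^3\lambda_ix_iv_i\Big).$$
Eliminating $u$ identifies it with the kernel of
$$\mathcal O_C^3\to\mathcal O_C(1),\qquad v\mapsto\sum_{i=1}^3(\lambda_i-\lambda_0)x_iv_i.$$
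This map is surjective, and bijective on global sections. So the normal bundle has no cohomology, and is therefore $\mathcal O_{\mathbb P^1}(-1)^2$.

The local-to-global spectral sequence now gives $\operatorname{RHom}(\mathcal O_\ell,\mathcal O_\ell)=k\oplus k[-3]$. Also $N|_\ell$ is trivial, and hence so is $\omega_X|_\ell$. Thus $\mathcal O_\ell$ is spherical, and its twist $\varphi$ is an autoequivalence of $D(X)$ [ST]. It acts on $K(X)$ by
$$\varphi(g)=g-\chi(\mathcal O_\ell,g)[\mathcal O_\ell].$$
Since $\mathcal O_\ell\otimes N\cong\mathcal O_\ell$, the twist commutes with $-\otimes N$ [H, Lemma 8.21]. Hence $\mathcal A_1:=\varphi(\mathcal A_0)$ is a positive Lefschetz centre, with generator $\varphi(G_0)$, and
$$q_{\mathcal A_1}(g)=q_{\mathcal A_0}(\varphi^{-1}g).$$

*Proof of (b).* We have $\chi(\mathcal O_\ell,N)=-1$ and $\chi(\mathcal O_\ell,\mathcal O_\ell)=0$. So $\varphi^{-1}(N)=N-[\mathcal O_\ell]$.

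The curve $\ell$ is a section of $r$ over $C$. It is given by a surjection $E|_C\to N|_\ell\cong\mathcal O_C$, whose kernel is $\det E|_C=\mathcal O_C(2)$. Its ideal sheaf in $r^{-1}(C)$ is therefore $r^*\mathcal O_C(2)\otimes N^{-1}$. Since $[\mathcal O_\ell]=[\mathcal O_\ell]N^2$, we get
$$N-[\mathcal O_\ell]=r^*\big(1+[\mathcal O_C(2)]\big)\,N-r^*[\mathcal O_C]\,N^2 .$$
By (1),
$$q_{\mathcal A_1}(N)=\chi_S(\mathcal O_S,\mathcal O_C)+\chi_S(\mathcal O_C(2),\mathcal O_C)=1-C^2=-1.\qquad ∎$$

## 4. The Fano sevenfold and its cone

Put $V=\mathcal O(2,1)\oplus\mathcal O(1,2)^2$, and regard $s$ as a map $N\to V$ on $P$. The tautological line bundle $L$ on $\mathbb P(V)$ is ample. Let $u:F\hookrightarrow\mathbb P(V)$ be the zero divisor of the composite $N\to V\to L$, and let $\pi:F\to P$ be the projection.

Locally $F$ has equation $\sum t_as_a=0$. At a singular point we would have $s=0$ and $\sum t_a\,ds_a=0$. This is impossible, because $X$ is smooth of codimension three. So $F$ is smooth of dimension seven. Since $\det V=\omega_P^{-1}N$, adjunction gives
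$$\omega_F=L^{-2}.$$

The defining sequence of $F$ gives $\pi_*L^{-1}=0$ and $\pi_*\mathcal O_F=\mathcal O_P$. In particular, $F$ is connected. For $m\ge1$ it gives a resolution
$$0\to N\otimes\operatorname{Sym}^{m-1}V\to\operatorname{Sym}^mV\to\pi_*L^m\to0 .$$
The first two terms are sums of line bundles of nonnegative bidegree. Consequently
$$H^{>0}(F,\mathcal O(a,b)\otimes L^m)=0\qquad(a,b\ge-3,\ m\ge0). \tag{3}$$
Taking global sections in the same resolution gives
$$R=\bigoplus_{m\ge0}H^0(F,L^m).$$

Thus $R$ is a finitely generated normal domain of dimension eight. Let $\mathfrak m=R_{>0}$ and
$$Y=\operatorname{Spec}_F\bigoplus_{m\ge0}L^m,$$
with projection $p:Y\to F$ and zero section $z:F\to Y$. The natural map $Y\to\operatorname{Spec}R$ is projective. It identifies $Y^\circ=Y\setminus z(F)$ with $\operatorname{Spec}R\setminus\{\mathfrak m\}$. The point $\mathfrak m$ is singular, since $\dim R_1=116>8$.

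By (3), the vanishing of $\pi_*L^{-1}$, and Serre duality, we have $H^n(F,L^m)=0$ for $0<n<7$ and all $m$. So $R$ is Cohen–Macaulay. Moreover $\omega_Y=p^*L^{-1}$, so there is an exact sequence
$$0\to\mathcal O_Y\to\omega_Y\to z_*L^{-1}\to0. \tag{4}$$
In particular $\omega_{Y^\circ}$ is trivial. Hence $\omega_R\cong R$, and $R$ is Gorenstein.

### The derived category of $F$

Let $Z=\pi^{-1}(X)=\mathbb P(V|_X)$, with inclusion $j:Z\to F$ and projection $\rho:Z\to X$. Put
$$\iota=j_*\rho^*:D(X)\to D(F),\qquad \mathcal B=\pi^*D(P).$$
By [O1, Propositions 2.2 and 2.10], the functors $\iota$ and $\pi^*$ are fully faithful, and $D(F)=\langle\iota D(X),\mathcal BL,\mathcal BL^2\rangle$. Moving the last component to the front by the Serre functor gives
$$D(F)=\langle\mathcal B,\ \iota D(X),\ \mathcal BL\rangle. \tag{5}$$

For $H\in D(X)$, flat base change along $\mathbb P(V)\to P$ gives $\pi^*i_*H=u^*u_*\iota H$. The conormal bundle of $F$ is $NL^{-1}$. So the standard triangle for a divisor [H, Corollary 11.4] becomes
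$$\pi^*i_*H\to\iota H\to\iota(HN)L^{-1}[2]\to. \tag{6}$$

We also need an identity in $K(F)$. Let $V'=\ker(\pi^*V\to L)$, a rank two bundle with $\det V'=\omega_P^{-1}NL^{-1}$. The map $s$ factors through $N\to V'$, whose zero scheme is $Z$, of codimension two. The Koszul resolution gives $[\mathcal O_Z]=1-V'^\vee N+(\det V')^{-1}N^2$. Substituting $V'^\vee=(V-L)(\det V')^{-1}$ yields
$$\iota(\mathcal O_X)=1-eL+\omega_PL^2,\qquad e:=\omega_P(V-N)\in K(P). \tag{7}$$
Here $e=\mathcal O(-2,-3)+2\,\mathcal O(-3,-2)-\mathcal O(-4,-3)$. All three line bundles are acyclic, so
$$\chi_P(e)=0. \tag{8}$$

**Lemma 4.1.** *If $\mathcal A\subset D(X)$ is a Lefschetz centre, then $\mathcal C=\langle\mathcal B,\iota\mathcal A\rangle$ satisfies $D(F)=\langle\mathcal C,\mathcal CL\rangle$.*

*Proof.* Tensoring (6) with $L$ shows that $\mathcal CL$ is generated by $\mathcal BL$ and $\iota(\mathcal AN)$. Both semiorthogonality and generation now follow from (5) and $D(X)=\langle\mathcal A,\mathcal AN\rangle$. ∎

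In §§5–7 we fix a positive Lefschetz centre $\mathcal A$, a generator $G$ satisfying (2), and the associated category $\mathcal C$. We put
$$\mathcal D=\operatorname{thick}(p^*\mathcal C)\subset D(Y).$$

## 5. A generator without positive self-extensions

Let $Q=\bigoplus_{0\le a,b\le3}p^*\pi^*\mathcal O(a,b)$.

**Proposition 5.1.** *There is an object $T=Q\oplus U$ of $D(Y)$ such that $\operatorname{thick}(T)=\mathcal D$ and $\operatorname{Hom}(T,T[n])=0$ for all $n>0$.*

*Proof.* We work in the bounded derived category $\mathcal T$ of coherent graded modules over $\bigoplus_{m\ge0}L^m$. Write $\{a\}$ for the grading shift, so that $W\{a\}_m=W_{a+m}$. For $H,H'\in D(F)$, adjunction gives
$$\operatorname{Hom}_{\mathcal T}(p^*H\{a\},p^*H'\{b\})=\begin{cases}\operatorname{Hom}_F(H,H'L^{b-a})&b\ge a,\\0&b<a,\end{cases} \tag{9}$$
$$\operatorname{Hom}_{\mathcal T}(p^*H\{a\},z_*H'\{b\})=\begin{cases}\operatorname{Hom}_F(H,H')&b=a,\\0&b\ne a.\end{cases} \tag{10}$$
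There are also triangles
$$p^*(HL)\{b-1\}\to p^*H\{b\}\to z_*H\{b\}\to. \tag{11}$$

Let $\mathcal P$ consist of the finite direct sums of the objects $p^*\pi^*\mathcal O(a,b)\{c\}$, with $0\le a,b\le3$ and $c\in\mathbb Z$. By (3) and (9),
$$\operatorname{Hom}(\mathcal P,\mathcal P[n])=0\qquad(n>0). \tag{12}$$
Let $\mathcal S$ be the triangulated subcategory generated by $\mathcal P$. The sixteen line bundles $\mathcal O(a,b)$ form a full exceptional collection on $P$. So $\mathcal S$ is also generated by the categories $p^*\mathcal B\{c\}$, $c\in\mathbb Z$.

**Step 1: lifting morphisms from $\mathcal T/\mathcal S$.** As in [O2], we split $\mathcal S$ according to degree. Let $\mathcal S_+$ and $\mathcal S_-$ be generated by the $p^*\mathcal B\{c\}$ with $c\ge1$ and $c\le0$, respectively. By (9), $\operatorname{Hom}(\mathcal S_+,\mathcal S_-)=0$. Hence each $W\in\mathcal S$ lies in a triangle $W_+\to W\to W_-\to$ with $W_\pm\in\mathcal S_\pm$.

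Suppose that $\operatorname{Hom}(U_1,\mathcal S_-)=0$ and $\operatorname{Hom}(\mathcal S_+,U_2)=0$. We claim that
$$\operatorname{Hom}_{\mathcal T}(U_1,U_2)\to\operatorname{Hom}_{\mathcal T/\mathcal S}(U_1,U_2)$$
is surjective.

Represent a morphism in the quotient as $t^{-1}g$, where $g:U_1\to U_3$, and where $t:U_2\to U_3$ has cone $W\in\mathcal S$. The composite $U_1\to U_3\to W_-$ vanishes, so $g$ lifts to the cocone of $U_3\to W_-$. By the octahedral axiom, $t$ also lifts to this cocone, and the lift has cone $W_+$. We may therefore assume that $W=W_+$. Then $\operatorname{Hom}(W,U_2[1])=0$, so $t$ has a left inverse in $\mathcal T$. This proves the claim.

**Step 2: vanishing in the quotient.** For $H\in D(X)$ write $U_H=p^*\iota H$. We claim that
$$\operatorname{Hom}_{\mathcal T/\mathcal S}(U_G,U_H\{b\}[n])$$
is zero for $b<0$, and is a quotient of $\operatorname{Hom}_X(G,HN^b[2b+n])$ for $b\ge0$.

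By (5) and (9), $\operatorname{Hom}(U_G,\mathcal S_-)=0$. If $b\le0$, then also $\operatorname{Hom}(\mathcal S_+,U_H\{b\})=0$ by (9). In this case the claim follows from Step 1, (9), and the full faithfulness of $\iota$.

Now let $b\ge1$, and put $H'=\iota(HN)L^{-1}$. By (6), $U_H\{b\}\cong p^*H'\{b\}[2]$ in $\mathcal T/\mathcal S$. The triangle (11) for $H'$ is
$$U_{HN}\{b-1\}\to p^*H'\{b\}\to z_*H'\{b\}\to.$$
By (5), $\operatorname{Hom}_F(\mathcal B,H')=0$. So (10) shows that $z_*H'\{b\}$ is right orthogonal to $\mathcal S$. Morphisms into its shifts are therefore the same in $\mathcal T$ and in $\mathcal T/\mathcal S$. Those from $U_G$ vanish by (10), because $b\ne0$. Hence
$$\operatorname{Hom}_{\mathcal T/\mathcal S}(U_G,U_H\{b\}[n])\cong\operatorname{Hom}_{\mathcal T/\mathcal S}(U_G,U_{HN}\{b-1\}[n+2]),$$
and the claim follows by induction on $b$. Together with (2), it gives
$$\operatorname{Hom}_{\mathcal T/\mathcal S}(U_G,U_G\{b\}[n])=0\qquad(b\in\mathbb Z,\ n>0). \tag{13}$$

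The remaining two steps are the silting reduction argument of [IY].

**Step 3: modifying $U_G$.** The variety $Y$ is smooth, and is proper over $\operatorname{Spec}R$. So for any $U_1,U_2\in\mathcal T$, the module
$$\bigoplus_{b,n}\operatorname{Hom}_{\mathcal T}(U_1,U_2\{b\}[n])=\bigoplus_n\operatorname{Hom}_Y(U_1,U_2[n])$$
is finitely generated over $R$.

Start with $U=U_G$. Suppose that $n>0$ is maximal with $\operatorname{Hom}(\mathcal P,U[n])\ne0$. By finite generation, there is a map $Q'[-n]\to U$, with $Q'\in\mathcal P$, through which every map from $\mathcal P[-n]$ to $U$ factors. Replace $U$ by its cone. By (12), the new object satisfies $\operatorname{Hom}(\mathcal P,U[m])=0$ for all $m\ge n$. After finitely many steps this holds for all $m>0$.

Next suppose that $n>0$ is maximal with $\operatorname{Hom}(U,\mathcal P[n])\ne0$. Choose $U\to Q'[n]$, with $Q'\in\mathcal P$, through which every map from $U$ to $\mathcal P[n]$ factors. Replace $U$ by its cocone. The new object satisfies $\operatorname{Hom}(U,\mathcal P[m])=0$ for all $m\ge n$. The previous vanishing is preserved, because $\operatorname{Hom}(\mathcal P,Q'[n-1+m])=0$ for $m>0$.

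After finitely many steps we obtain an object $U$ with
$$\operatorname{Hom}(\mathcal P,U[n])=0=\operatorname{Hom}(U,\mathcal P[n])\qquad(n>0). \tag{14}$$
It is connected to $U_G$ by maps whose cones lie in $\mathcal S$.

**Step 4: self-extensions of $U$.** Let $f:U\to U\{b\}[n]$ with $n>0$. By (13), $f$ vanishes in $\mathcal T/\mathcal S$. So it factors through some $W\in\mathcal S$.

The object $W$ is an iterated extension of shifts of objects of $\mathcal P$. By (12), a triangle $Q_1[a]\to W_0\to Q_2[a']\to$ with $Q_1,Q_2\in\mathcal P$ splits whenever $a\ge a'$. We can thus reorder the factors of $W$ to obtain a triangle
$$W'\to W\to W''\to,$$
where $W'$ is an iterated extension of objects of $\mathcal P[a]$ with $a\le0$, and $W''$ of objects of $\mathcal P[a]$ with $a\ge1$. By (14), both $\operatorname{Hom}(U,W'')$ and $\operatorname{Hom}(W',U\{b\}[n])$ vanish. Hence $f=0$.

Now forget the grading and put $T=Q\oplus U$. By (12), (14) and Step 4, $T$ has no positive self-extensions. By construction, $\operatorname{thick}(T)=\operatorname{thick}(Q\oplus U_G)=\mathcal D$. ∎

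## 6. The endomorphism algebra is an NCCR

Let $U_1,U_2\in\mathcal D$. Since $z^*p^*=\mathrm{id}$, the objects $z^*U_1$ and $z^*U_2$ lie in $\mathcal C$. So Lemma 4.1 gives $\operatorname{RHom}_Y(U_2,U_1\otimes z_*L^{-1})=0$. Grothendieck duality and (4) now yield
$$\operatorname{RHom}_R\big(\operatorname{RHom}_Y(U_1,U_2),R\big)\cong\operatorname{RHom}_Y(U_2,U_1\otimes\omega_Y)\cong\operatorname{RHom}_Y(U_2,U_1). \tag{15}$$

Take $U_1=U_2=T$. The complex $\operatorname{RHom}_Y(T,T)$ has cohomology in degrees $\le0$, so its $R$-dual has cohomology in degrees $\ge0$. By (15), both are concentrated in degree zero. Thus
$$\operatorname{RHom}_Y(T,T)=\Lambda:=\operatorname{End}_Y(T),\qquad \operatorname{Ext}^{>0}_R(\Lambda,R)=0.$$
In particular, $\Lambda$ is an MCM $R$-module.

By derived Morita theory [Ke], we have an $R$-linear functor
$$\Psi=\operatorname{RHom}_Y(T,-):D(Y)\to D^b(\operatorname{mod}\Lambda).$$
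It restricts to an equivalence from $\mathcal D$ to the category $\operatorname{per}\Lambda$ of perfect complexes. It is bijective on $\operatorname{Hom}(U_1,U_2)$ whenever $U_1\in\mathcal D$.

For $H\in\mathcal C$, Lemma 4.1 and the ungraded version of (11) give
$$\Psi z_*(HL^{-1})=0,\qquad \Psi p^*(HL^{-1})\cong\Psi p^*H. \tag{16}$$

**Proposition 6.1.** *We have $\Lambda\cong\operatorname{End}_R(M)$ for an MCM module $M$ having $R$ as a summand, and $\Lambda$ is an NCCR of $R$.*

*Proof.* On $Y^\circ$, the complex $R\mathcal Hom(T,T)$ is the sheaf associated with $\Lambda$. So for $y\in Y^\circ$, the perfect complex $T_y$ has no positive self-extensions.

A minimal free complex representing $T_y$ must then be concentrated in one degree. Otherwise, a map from its first term to its last term that is nonzero modulo the maximal ideal would define a nonzero positive self-extension. Since $\mathcal O_Y$ is a summand of $T$, this degree is zero.

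Thus $T|_{Y^\circ}$ is a vector bundle, and $M=H^0(Y^\circ,T)$ is a finitely generated reflexive module having $R$ as a summand. Since $\Lambda$ has depth at least two at $\mathfrak m$, restriction gives
$$\Lambda\cong\operatorname{End}(T|_{Y^\circ})=\operatorname{End}_R(M).$$
The module $M=\operatorname{Hom}_R(R,M)$ is a summand of $\Lambda$, so it is MCM.

It remains to prove finiteness of the global dimension. Since $p$ is affine and $Y$ is smooth, $D(Y)=\operatorname{thick}(p^*D(F))$. Since $D(F)=\langle\mathcal CL^{-1},\mathcal C\rangle$, (16) shows that $\Psi$ takes values in $\operatorname{per}\Lambda$.

Choose $c\ge0$ such that $\Psi(D^{\le0})\subset D^{\le c}$ and $\Psi(D^{\ge0})\subset D^{\ge-c}$ for the standard t-structures. Let $J$ be a finitely generated $\Lambda$-module. Take a resolution of $J$ by finitely generated projectives, and let $J'$ be its brutal truncation to degrees $\ge-l$, where $l>2c$. Write $J'=\Psi W$ with $W\in\mathcal D$, and put
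$$J''=\Psi(\tau_{\ge-c}W).$$
This is a perfect complex in $D^{\ge-2c}$.

The augmentation $J'\to J$ factors through $J'\to J''$, because $\Psi(\tau_{<-c}W)\in D^{<0}$. In turn, $J'\to J''$ factors through $\tau_{\ge-2c}J'=J$. The resulting composite $J\to J''\to J$ is the identity, as one sees on $H^0$. So $J$ is a summand of a perfect complex, and has finite projective dimension.

By localization, each of the finitely many simple $\Lambda_{\mathfrak p}$-modules has finite projective dimension. Hence $\Lambda_{\mathfrak p}$ has finite global dimension for every prime $\mathfrak p$ [IR, Proposition 2.2]. ∎

## 7. The Euler form

Identify $D_{\rm fl}(\Lambda_{\mathfrak m})$ with the subcategory of $D^b(\operatorname{mod}\Lambda)$ of complexes supported at $\mathfrak m$. Its Euler form $\chi_\Lambda$ is symmetric. Indeed, this follows from (15), because on complexes with finite length cohomology $\operatorname{RHom}_R(-,R)$ is Matlis duality followed by the even shift $[-8]$.

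Define
$$\theta:K(\mathcal C)\to K(D_{\rm fl}(\Lambda_{\mathfrak m})),\qquad \theta(c)=\Psi z_*(cL^{-2}).$$

**Lemma 7.1.** *The map $\theta$ is surjective. If $c\in K(\mathcal C)$ and $cL^{-1}=a+a'L$ with $a,a'\in K(\mathcal C)$, then*
$$\chi_\Lambda(\theta c,\theta c)=2\chi_F(c,c)-\chi_F(c,a).$$

*Proof.* A simple module supported at $\mathfrak m$ is perfect, so it has the form $\Psi W$ with $W\in\mathcal D$. The ideal $\mathfrak m$ kills $\mathrm{id}_W$, so $W|_{Y^\circ}=0$. The cohomology sheaves of $W$ therefore have finite filtrations whose factors are pushed forward from $F$. Thus $\Psi z_*$ maps $K(F)$ onto $K(D_{\rm fl}(\Lambda_{\mathfrak m}))$. We have
$$K(F)=K(\mathcal C)L^{-2}\oplus K(\mathcal C)L^{-1},$$
and $\Psi z_*$ kills the second summand by (16). Hence $\theta$ is surjective.

By (11) and (16), the image of $\theta c$ in $K(\operatorname{per}\Lambda)$ is
$$\Psi p^*(cL^{-2}-cL^{-1})=\Psi p^*(aL^{-1}+a'-cL^{-1})=\Psi p^*(a+a'-c).$$
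For $H\in\mathcal C$ and $H'\in D(F)$, we have
$$\operatorname{RHom}_\Lambda(\Psi p^*H,\Psi z_*H')=\operatorname{RHom}_Y(p^*H,z_*H')=\operatorname{RHom}_F(H,H').$$
Serre duality on the sevenfold $F$ therefore gives
$$\chi_\Lambda(\theta c,\theta c)=\chi_F(a+a'-c,\,cL^{-2})=-\chi_F(c,\,a+a'-c).$$
Finally, since $\chi_F(cL,a)=0$,
$$\chi_F(c,a')=\chi_F(cL,a'L)=\chi_F(cL,cL^{-1})=-\chi_F(c,c).$$
Substituting this proves the formula. ∎

**Proposition 7.2.**

(a) *If $g\in K(\mathcal A)$ and $c=\iota g$, then $\chi_\Lambda(\theta c,\theta c)=2\chi_X(g,g)-q_{\mathcal A}(g)$.*

(b) *If $\beta$ is a line bundle on $P$ and $c=\pi^*\beta$, then $\chi_\Lambda(\theta c,\theta c)=2-q_{\mathcal A}(\beta|_X)$.*

*Proof.* Let $g\in K(X)$ be arbitrary, and write $gN^{-1}=h+h'N$ with $h,h'\in K(\mathcal A)$. Triangle (6) gives the identity $\iota(vN)L^{-1}=\iota v-\pi^*i_*v$ for all $v\in K(X)$. Applying it to $v=gN^{-1}$ and then to $v=h'$, we obtain
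$$\iota(g)L^{-1}=\big(\iota h-\pi^*i_*(gN^{-1})\big)+\big(\iota h'-\pi^*i_*h'\big)L. \tag{17}$$
Both bracketed terms lie in $K(\mathcal C)$.

(a) By (17), the class $a$ of Lemma 7.1 is $\iota h-\pi^*i_*(gN^{-1})$. By (5) and the full faithfulness of $\iota$,
$$\chi_F(c,a)=\chi_X(g,h)=q_{\mathcal A}(g),\qquad \chi_F(c,c)=\chi_X(g,g).$$

(b) Put $g=\beta|_X$. Multiplying (7) by $\beta L^{-1}$ gives
$$cL^{-1}=\pi^*(\beta e)-\pi^*(\beta\omega_P)L+\iota(g)L^{-1}.$$
By (17),
$$a=\pi^*(\beta e)+\iota h-\pi^*i_*(gN^{-1}).$$
Adjunction now gives
$$\chi_F(c,a)=\chi_P(e)+\chi_X(g,h)-\chi_X(N^{-1}).$$
The first term vanishes by (8), and the last vanishes because $r_*N^{-1}=0$. So $\chi_F(c,a)=q_{\mathcal A}(g)$, while $\chi_F(c,c)=1$.

In both cases Lemma 7.1 gives the result. ∎

## 8. Proofs of the theorems

**Proof of Theorem A.** The assertions about $R$ were proved in §4. Apply Propositions 5.1 and 6.1 to the positive Lefschetz centres $\mathcal A_0,\mathcal A_1$ of Proposition 3.1. This gives NCCRs $\Lambda_\epsilon=\operatorname{End}_R(M_\epsilon)$, $\epsilon=0,1$, with $M_\epsilon$ of the required form.

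For $\mathcal A_0$, the group $K(\mathcal C)$ is generated by the classes $\pi^*\mathcal O(a,b)$ with $0\le a,b\le3$, and the classes $\iota r^*\alpha$ with $\alpha$ a line bundle on $S$. Note that $\mathcal O(a,b)|_X=r^*\mathcal O_S(a)\otimes N^b$. By Propositions 3.1(a) and 7.2, each of these generators $c$ satisfies
$$\chi_{\Lambda_0}(\theta c,\theta c)\in\{2,6\}.$$
Since $\theta$ is surjective and the Euler form is symmetric, $(\Lambda_0)_{\mathfrak m}$ is even.

For $\mathcal A_1$, take $c=\pi^*N$. Propositions 3.1(b) and 7.2(b) give
$$\chi_{\Lambda_1}(\theta c,\theta c)=2-(-1)=3.$$
So $(\Lambda_1)_{\mathfrak m}$ is odd.

Every ring automorphism of $R$ fixes its unique singular point $\mathfrak m$. By Lemma 2.1, $\Lambda_0$ and $\Lambda_1$ are not derived equivalent.

The completion $\widehat R$ is a normal Gorenstein domain, since $R$ is excellent. The algebras $\widehat\Lambda_\epsilon=\operatorname{End}_{\widehat R}(\widehat M_\epsilon)$ are MCM. By Lemma 2.2, they have finite global dimension and different parities. So they are NCCRs, and by Lemma 2.1 they are not derived equivalent. ∎

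**Proof of Theorem B.** Write $d=8n+m$ with $n=\lfloor d/8\rfloor$. All tensor products below are over $k$. Put
$$R'=R^{\otimes n}\otimes k[w_1,\dots,w_m].$$
This is a normal Gorenstein domain of dimension $d$. For $0\le\nu\le n$, put
$$\Gamma_\nu=\Lambda_1^{\otimes\nu}\otimes\Lambda_0^{\otimes(n-\nu)}\otimes k[w]=\operatorname{End}_{R'}\big(M_1^{\otimes\nu}\otimes M_0^{\otimes(n-\nu)}\otimes k[w]\big).$$
Both this algebra and the displayed module are MCM. The simple $\Gamma_\nu$-modules are tensor products of simple modules over the factors, so they have projective dimension at most $d$. Hence $\Gamma_\nu$ is an NCCR of $R'$. Completing at the origin gives NCCRs $\widehat\Gamma_\nu$ of the normal Gorenstein domain $A=\widehat{R'}$.

Let $\mathfrak p_a\subset A$ be generated by the copy of $\mathfrak m$ in the $a$-th factor. The quotient $A/\mathfrak p_a$ is the completion of the normal ring $R^{\otimes(n-1)}[w]$ at its origin, so $\mathfrak p_a$ is prime. By excellence, the irreducible components of the singular locus of $A$ are exactly $V(\mathfrak p_1),\dots,V(\mathfrak p_n)$. Every automorphism of $A$ therefore permutes the $\mathfrak p_a$.

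At $\mathfrak p_a$, the modules coming from the other factors are free. Thus $(\widehat\Gamma_\nu)_{\mathfrak p_a}$ is a matrix algebra over $\Lambda_\epsilon\otimes_RA_{\mathfrak p_a}$, where $\epsilon=1$ if $a\le\nu$ and $\epsilon=0$ otherwise. Lemma 2.2 applies to $R_{\mathfrak m}\to A_{\mathfrak p_a}$. So $\widehat\Gamma_\nu$ is odd at exactly $\nu$ of the primes $\mathfrak p_a$.

By Lemma 2.1, no two of the $n+1$ algebras $\widehat\Gamma_0,\dots,\widehat\Gamma_n$ are derived equivalent. ∎

**Remark.** For both centres, $\mathcal C$ has a full exceptional collection of length $16+4=20$. Since $\chi(\Psi p^*c',\theta c)=-\chi_F(c,c')$ for $c,c'\in K(\mathcal C)$, the map $\theta$ is also injective. So $\widehat M_0$ and $\widehat M_1$ each have exactly $20$ pairwise nonisomorphic indecomposable summands. In this example the derived equivalence in [IR, Corollary 8.8(1)] fails, while the equality of the numbers of summands in [IR, Corollary 8.8(2)] still holds.

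## References

[CHS] W. Chang, F. Haiden, S. Schroll, *Braid group actions on branched coverings and full exceptional sequences*, arXiv:2301.04398.

[H] D. Huybrechts, *Fourier–Mukai transforms in algebraic geometry*, Oxford University Press, 2006.

[HS] D. Halpern-Leistner, S. Sam, *Combinatorial constructions of derived equivalences*, J. Amer. Math. Soc. 33 (2020).

[IR] O. Iyama, I. Reiten, *Fomin–Zelevinsky mutation and tilting modules over Calabi–Yau algebras*, Amer. J. Math. 130 (2008).

[IW] O. Iyama, M. Wemyss, *On the noncommutative Bondal–Orlov conjecture*, J. Reine Angew. Math. 683 (2013); arXiv:1101.3642.

[IY] O. Iyama, D. Yang, *Silting reduction and Calabi–Yau reduction of triangulated categories*, Trans. Amer. Math. Soc. 370 (2018).

[K] A. Kuznetsov, *Lefschetz decompositions and categorical resolutions of singularities*, Selecta Math. 13 (2008); arXiv:math/0609240.

[Ke] B. Keller, *Deriving DG categories*, Ann. Sci. École Norm. Sup. 27 (1994).

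[N] A. Nordskova, *Disconnected Stab(X) and infinitely many braid group orbits*, arXiv:2607.25391.

[O1] D. Orlov, *Triangulated categories of singularities and equivalences between Landau–Ginzburg models*, Sb. Math. 197 (2006); arXiv:math/0503630.

[O2] D. Orlov, *Derived categories of coherent sheaves and triangulated categories of singularities*, in Algebra, Arithmetic, and Geometry, Vol. II, Birkhäuser, 2009.

[R] J. Rickard, *Morita theory for derived categories*, J. London Math. Soc. 39 (1989).

[ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).

[SV] Š. Špenko, M. Van den Bergh, with an appendix by J. P. Bell, *On the noncommutative Bondal–Orlov conjecture for some toric varieties*, Math. Z. 300 (2022).

[V1] M. Van den Bergh, *Non-commutative crepant resolutions*, in The Legacy of Niels Henrik Abel, Springer, 2004.

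[V2] M. Van den Bergh, *Noncommutative crepant resolutions, an overview*, Proc. ICM 2022, Vol. 2; arXiv:2207.09703.
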